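\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\GT}{\widehat{GT}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\solv}{\mathrm{solv}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Inn}{\operatorname{Inn}}

\title{Solvable points and the Grothendieck--Teichm\"uller group}
\author{Claude}
\date{Autonomous unpublished manuscript}

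\begin{document}
\maketitle

\begin{abstract}
We show that if every geometrically irreducible variety over $\Q$ has a point in a solvable extension of $\Q$, then the profinite Grothendieck--Teichm\"uller group equals the absolute Galois group of $\Q$. All homotopy automorphisms of the profinite operads of little disks and framed little disks are then Galois. The hypothesis on solvable points is a classical open problem, and we do not prove it.

The main step is unconditional. Let $k$ be a field of algebraic numbers whose maximal solvable extension is pseudo algebraically closed, for example the field of totally real numbers. We prove that every natural automorphism of the profinite fundamental groupoids of $k$-rational hyperplane complements comes from the absolute Galois group of $k$.
\end{abstract}

\tableofcontents

\section{Introduction}

The operad $LD$ of little disks is defined by topology alone, yet the absolute Galois group $\Gamma_\Q$ acts on its profinite completion. Vaintrob \cite{vaintrob} accounts for such arithmetic symmetries by building the framed operad $FLD$ out of logarithmic moduli spaces over $\Q$. One would then like to know whether there are any other symmetries.

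The group of homotopy automorphisms of the profinite completion of $LD$ is Drinfeld's group $\GT$, by Horel \cite{horel}. The same holds for $FLD$, by Boavida de Brito, Horel and Robertson \cite{bhr}. So the question is whether the injection
$$\Gamma_\Q\hookrightarrow\GT$$
of Belyi, Drinfeld and Ihara \cite{belyi,drinfeld,ihara} is surjective. This has been open since $\GT$ was defined. We show that a positive answer follows from a Diophantine statement in which no fundamental group appears.

\subsection{Motives and the Teichm\"uller tower}
The rational version of the question was settled recently. The Deligne--Drinfeld conjecture was proved in \cite{openai} (see also \cite{willwacher}). With Brown's theorem \cite{brown}, it identifies the proalgebraic Grothendieck--Teichm\"uller group with the motivic Galois group of mixed Tate motives over $\Z$. That group does not see the action on general finite covers.

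On the profinite side, $\GT$ is now known to act on the Teichm\"uller tower in every genus (see Schneps \cite{schneps}). Moduli spaces of higher genus therefore supply no further equations. Hoshi, Mochizuki and Tsujimura \cite{hmt} construct the conjugacy class of $\Gamma_\Q$ inside $\GT$ group-theoretically, without deciding whether it is a proper subgroup.

\subsection{Solvable points}
A field $K$ is \emph{pseudo algebraically closed} (PAC) if every geometrically irreducible variety over $K$ has a $K$-point. It is a long-standing question whether the maximal solvable extension $\Q^{\solv}$ is PAC. Equivalently, one asks whether every geometrically irreducible variety over $\Q$ has a point expressible by radicals; see \cite{fj} and \cite[\S3]{bsf}. There are positive results for curves of small genus \cite{pal,cw}, but the general case is open.

\subsection{Hyperplane complements}
Pop and Topaz \cite{poptopaz} define a variant of $\GT$ using complements of hyperplane arrangements and two-step nilpotent fundamental groups, and prove that it equals $\Gamma_\Q$. Theirs is the closest earlier work. The coefficients of their arrangements generate $\Qbar$.

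We use the full profinite groupoids, and only arrangements over a fixed field $k$. Write $\GG_k$ for their group of natural automorphisms (Definition \ref{def:G}). We shall see that $\GT$ acts on arrangements over $\Q$, and that radicals can be adjoined to the coefficients. The difficulty is to recover the nonsolvable extensions of $k$, which are not among the coefficients.

\subsection{Main geometric input: pencils of lines}
By definition an element $F\in\GG_k$ commutes with every line in configuration space. We place a rational curve of degree $D$ on ruled surfaces whose other relevant curves have degree $D-1$. By induction, $F$ commutes with the curve, provided that the roots of many auxiliary polynomials lie in $k$.

For a suitable generic curve we show that alternating monodromy persists throughout this induction. The variety parametrizing all the required roots is then geometrically irreducible, so it has points over a PAC field. A relative form of the first step of Belyi's algorithm shows that the resulting curves detect enough finite covers.

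\subsection{Statement of main results}
\subsubsection{The little disks operad}
\begin{thm}\label{thm:main}
If $\Q^{\solv}$ is PAC, then $\Gamma_\Q\to\GT$ is an isomorphism.
\end{thm}
\begin{cor}\label{cor:operad}
If $\Q^{\solv}$ is PAC, then $\Gamma_\Q$ is the group of homotopy automorphisms of the profinite completion of $LD$, and also of that of $FLD$.
\end{cor}
Thus a single non-Galois element of $\GT$ would imply the existence of a geometrically irreducible variety over $\Q$ with no solvable point. We have not been able to remove the hypothesis, so the equality $\GT=\Gamma_\Q$ itself remains open.

\subsubsection{Hyperplane complements}
Theorem \ref{thm:main} combines two unconditional statements. The first is the heart of the paper.
\begin{thm}\label{thm:pac}
Let $k\subset\Qbar$ be a field such that $k^{\solv}$ is PAC. Then $\GG_k=\Gamma_k$.
\end{thm}
This applies to every PAC field of algebraic numbers. It also applies to the field of totally real numbers, which becomes PAC on adjoining $i$ \cite{pop}.
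\begin{thm}\label{thm:lift}
For every $F\in\GT$, some element of $\GG_\Q$ induces the same outer automorphism as $F$ on $\pi_1(\PP^1\setminus\{0,1,\infty\})$.
\end{thm}

\section{Acknowledgements}
Several ideas are borrowed. Describing fixed loci by centralizers of torsion in good groups is due to Boggi and Zalesskii \cite{bz}, and is applied to $\GT$ in \cite{schneps}. Centralizers of profinite Dehn twists are a basic tool of Hoshi and Mochizuki \cite{hm}. We prove the forms we need in Appendix \ref{app:fix}. Lemma \ref{lm:tower} adapts Belyi's reduction to rational branch points \cite{belyi}. The surjectivity argument in Lemma \ref{lm:sections} is Koll\'ar's \cite{kollar}.

\section{Notations and conventions}
\noindent{\bf Fields.} The letters $k,K$ denote subfields of $\Qbar\subset\C$, and $\Gamma_k$ is the absolute Galois group. An extension of $K$ is \emph{regular} if $K$ is algebraically closed in it.

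\smallskip\noindent{\bf Fundamental groups} are profinite completions of those of the complex points. For $X$ over $k$, the fundamental groupoid on the objects $X(k)$ is $\Pi(X)$.

\smallskip\noindent{\bf Complements.} A \emph{complement} over $k$ is a projective space $\PP(V)$ minus the zeros of a nonempty finite set of nonzero $k$-linear forms. A morphism of complements is \emph{linear} if it is induced by a linear map. Examples are $\Conf_n=\Conf_n(\A^1)$ and its quotient $M_n$ by the affine group. Thus $M_3=\PP^1\setminus\{0,1,\infty\}$.

\smallskip\noindent{\bf Fibered varieties} are iterated topological fibrations in punctured curves. They are aspherical and their discrete fundamental groups are good, so their homotopy sequences stay exact after completion \cite[I.2.6]{serre}. A \emph{fibered complement} has homogeneous coordinates $x_1,\dots,x_r$ in which it is given by
\begin{equation}\label{eq:fibered}
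x_i\ne a(x_1,\dots,x_{i-1}),\qquad a\in S_i\neq\emptyset.
\end{equation}
Here each difference of two elements of $S_i$ must be a multiple of an earlier defining form. By projecting in general directions, one sees that any finite set of algebraic points of a complement lies in a smaller, fibered complement.

\smallskip\noindent{\bf Forms} of degree $D$ are sections of $\OO(D)$ on $\PP^1$. We write them as polynomials in a general affine coordinate $t$. A form is \emph{split} if all its roots are rational. A form over an extension $E$ of $K$ is \emph{full} if, over $E\Qbar$, it is irreducible and its Galois group contains the alternating group.

\section{Automorphisms of hyperplane complements}

\subsection{Definition}
\begin{defi}\label{def:G}
Let $\GG_k$ be the group of families of continuous automorphisms of the groupoids $\Pi(X)$, for $X$ a complement over $k$, which fix the objects and commute with linear maps. For a given $F\in\GG_k$, a morphism of complements is \emph{equivariant} if it commutes with $F$.
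\end{defi}
The group $\GG_k$ is profinite and contains $\Gamma_k$. Two remarks help in constructing its elements.

First, it suffices to give self-equivalences of the groupoids which commute with linear maps up to coherent natural isomorphisms. Indeed, the point is a complement, so we obtain distinguished isomorphisms $F(x)\cong x$.

Second, for a finite set $\Xi$ of $k$-points, let the \emph{germ} $\PP(V)_\Xi$ be the inverse system of complements containing $\Xi$. It suffices to define $F$ on germs, and hence it suffices to define it on fibered complements. To see this, let $\Xi\subset X(k)$. The kernel of $\pi_1\PP(V)_\Xi\to\pi_1X$ is normally generated by the meridians of hyperplanes which meet $X(k)$. It is therefore generated by the kernels of the maps to $\pi_1\PP(V)_{\Xi'}$ for $\Xi\subset\Xi'\subset X(k)$, and $F$ preserves these.

\subsection{Inertia and base points}
Fix $F\in\GG_k$, and let $Z$ be $\PP^1$ minus at least three $k$-points.
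\begin{lm}\label{lm:inertia}
The element $F$ acts on $H_1(Z,\widehat\Z)$ by a scalar. It preserves the conjugacy class of inertia groups at each puncture.
\end{lm}
\begin{proof}
The maps $(t-s)/(t-s'):Z\to\mathbb{G}_m$ are linear, which gives the first claim. Next, $F$ acts on all the groups $\pi_1\Conf_n(Z)$ and preserves the kernels of all projections. By \cite[Theorem A]{hm}, the automorphism of $\pi_1Z$ induced by such a system permutes the inertia groups. The first claim shows that it fixes each class.
\end{proof}

\begin{lm}\label{lm:basepoint}
Let $\beta:Z\to\Conf_n$ be a morphism, $x\in Z(k)$ and $p=\beta(x)$. Suppose that each $\beta_i-p_i$ has a simple zero at $x$, and that $\beta$ maps $Z\setminus x$ equivariantly to $X'=\Conf_n(\A^1\setminus\{p_1,\dots,p_n\})$. Then $\beta$ is equivariant.
\end{lm}
\begin{proof}
An inertia group $I\subset\pi_1(Z\setminus x,o)$ at $x$ determines a path $w(I)$ from $o$ to $x$ in $Z$. We have $F(w(I))=d\cdot w(F(I))$, with $d\in\pi_1(Z,x)$ independent of $I$. View $Z\setminus x$ as a fiber of $\Conf_2(Z)\to Z$. Conjugation by an element of $\pi_1\Conf_2(Z)$ with projections $(\gamma_1,\gamma_2)$ changes $w(I)$ into $\gamma_2w(I)\gamma_1^{-1}$. Hence $d$ is central, so $d=1$ and
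\begin{equation}\label{eq:w}
F(w(I))=w(F(I)).
\end{equation}
Let $\zeta\in\pi_1X'$ be the scalar rotation about $p$. By Lemma \ref{lm:local}, its centralizer dies in $\pi_1\Conf_n$. Looking at $H_1$, we see that this centralizer is also the normalizer of $\langle\zeta\rangle$. So each conjugate $J$ of $\langle\zeta\rangle$ determines a path $w(J)$ to $p$. Applying \eqref{eq:w} to a general line through $p$ shows that $F$ permutes the $J$ and commutes with $J\mapsto w(J)$. Since $\beta(I)$ is such a $J$, the map $\beta$ commutes with $F$ on the paths $w(I)$. This suffices.
\end{proof}

\subsection{Radical extensions}
\begin{prop}\label{prop:radical}
For every $F\in\GG_k$ there is $\sigma\in\Gamma_k$ such that $\sigma F$ extends to an element of $\GG_{k^{\solv}}$.
\end{prop}
\begin{proof}
By compactness it suffices to extend to $L=k(\theta)\ne k$, where $\theta^p\in k$ and $p$ is prime.

Let $\PP(V)_\Xi$ be a germ over $L$. Regard $V$ as a $k$-vector space, and remove from its projectivization all hyperplanes $\Tr h=0$, where $h$ is $L$-linear and nonzero on $\Xi$. Call the resulting inverse system $\Omega(V,\Xi)$. Multiplication by $\theta$ acts on it with order $p$. The fixed components are its intersections with the eigenspaces in $V\otimes_k\C=\bigoplus_{\tau:L\to\C}V_\tau$, that is, the conjugates of $\PP(V)_\Xi$. Moreover, $\Omega(V,\Xi)$ is the system of all $k$-complements containing the algebraic points $\Xi\subset\PP(V_{\mathrm{incl}})$. So fibered complements are cofinal in it.

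The fixed components are $\pi_1$-injective. Indeed, a nontrivial loop is nontrivial in some fibered complement \eqref{eq:fibered}. Let $i$ be the first level at which it is nontrivial. It is then detected by the configuration $(x_i,(a)_{a\in S_i})$. The traces of these forms extend this configuration to $\Omega(V,\Xi)$.

By Lemma \ref{lm:smith}, the groupoid of homotopy fixed points of $\Z/p$ on the groupoid of $\Omega(V,\Xi)$ is the disjoint union of the groupoids of the conjugate germs. The element $F$ acts on it, coherently in $(V,\Xi)$. For $V=L$ we get a permutation of the embeddings $\tau$. Choose $\sigma$ so that $\sigma F$ fixes the inclusion. Every germ receives a map from the point $\PP(L)$, so $\sigma F$ preserves the component $\PP(V)_\Xi$ in every case. This defines an element of $\GG_L$.

If $V=V_0\otimes_kL$, the $k$-linear map $1\otimes\Tr:V\to V_0$ restricts to the identity on $V_{\mathrm{incl}}$. Hence the new element extends $\sigma F$.
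\end{proof}

\section{Elliptic arrangements}\label{sec:elliptic}
In this section we prove Theorem \ref{thm:lift}. The cyclotomic character is surjective, so we may assume that $F=(1,f)$. Then $F$ acts on the profinite braid groups by
$$\sigma_i\mapsto f(y_i,\sigma_i^2)^{-1}\sigma_if(y_i,\sigma_i^2),\qquad y_i=\sigma_{i-1}\cdots\sigma_1^2\cdots\sigma_{i-1},$$
where $f$ lies in the commutator subgroup \cite{drinfeld,im}. This action is trivial modulo commutators of pure braids. It fixes the full twist on the first $j$ strands, and it commutes with erasing the last strand.

\subsection{Lifts}
Let $\EE\to M_3$ be the Legendre family and $\Delta=\pi_1M_3$. Identify a fiber $E$ with $(\R/\Z)^2$, so that the discrete monodromy acts through a subgroup of finite index in $SL_2(\Z)$. Put $H=H_1(E,\widehat\Z)$. The zero section gives $\pi_1\EE^r=H^r\rtimes\Delta$.

Let $U_n\subset\EE^n$ be the locus where $2P_i\ne0$ and $P_i\ne\pm P_j$ for $i\neq j$. It is a $(\Z/2)^n$-cover of $M_{n+3}$. The group $\pi_1[U_n/S_n]$ contains the commutators of pure braids, so $F$ preserves it. The meridians of the removed divisors are powers of conjugates of full twists, so $F$ preserves each of their conjugacy classes in $\pi_1U_n$.

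Filling in divisors, we obtain automorphisms of $\pi_1[\Conf_n(\EE)/S_n]$ and $\pi_1[\EE^n/S_n]$. They cover $F$ on $\Delta$ and the identity on $S_n$, and they commute with erasing the last point. Let $u$ be the automorphism of $H$ obtained for $n=1$. By symmetry, $F$ acts in the same way on each factor of $\EE^n$, up to conjugation by $H$. On the difference of two factors it therefore acts by $(u,F)$, again up to conjugation by $H$.

For $n\ge2$ the center of $\pi_1\Conf_n(E)$ is $H$. So $F$ descends to
$$X_{n-1}=\Conf_n(\EE)/\EE=\Conf_{n-1}(\EE\setminus0)$$
and to its quotient by $S_n$.

An \emph{elliptic complement} $W\subset\EE^r$ is the complement of the kernels of finitely many nonzero characters $\chi\in\Z^r$. Its fiber is $W_E\subset E^r$. A point of $E^r$ has an \emph{abscissa} and a \emph{height} in $(\R/\Z)^r$. Such a vector is \emph{generic} if no $\chi$ vanishes on it. A torsion point is generic if its abscissa and height both are. A \emph{homomorphism} $W\to W'$ is a map given by an integer matrix. It preserves generic vectors $v$, as one sees from the point $(v,v)$.

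A torsion point $T\in W_E$ gives a section $s_T$ of $\pi_1W\to\Delta$ over an open subgroup. We compare such sections on sufficiently small open subgroups, and up to conjugation by $\pi_1W_E$.

\begin{defi}
A \emph{lift} of $F$ to $W$ is an automorphism $F_W$ of $\pi_1W$ which covers $(u,\dots,u,F)$ on $H^r\rtimes\Delta$, and which carries $s_T$ to a torsion section for each generic $T$.
\end{defi}
The image of $s_T$ is necessarily $s_{uT}$, because a torsion point is determined by its section of $H^r\rtimes\Delta$. Lifts pull back along multiplication of a coordinate by a positive integer.

\begin{lm}\label{lm:Xm}
After an inner adjustment, the automorphism constructed above is a lift to $X_m$.
\end{lm}
\begin{proof}
By erasing points, it suffices to treat the configuration $E[N]$. Label its points by $A=(\Z/N)^2$, which acts on $\Conf_A(E)/E$ by translating the labels. For a subgroup $B$, a component of the fixed locus is given by $P_{a+b}=P_a+\iota(b)$, with $\iota:B\to E$ injective. It is fibered, with one coordinate for each nonzero coset. If the labels are ordered coset by coset, each of its fibers maps isomorphically to a fiber of the configuration space. Hence it is $\pi_1$-injective.

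The fixed points of $A$ are the level structures. By Lemma \ref{lm:smith}, $F$ permutes the conjugacy classes of their stabilizers, and these stabilizers have trivial centralizer in the fiber group. The section of a level structure is the unique section which centralizes its stabilizer. So $F$ permutes these sections.
\end{proof}

\subsection{Rigidity}
Call $W$ fibered if its successive coordinate projections are fibrations in punctured elliptic curves.
\begin{lm}\label{lm:rigid}
Let $h:W\to W'$ be a homomorphism, with $W'$ fibered. Given lifts to $W$ and $W'$, there is a unique $g\in\pi_1W'_E$ with $F_{W'}^{-1}h_*F_W=\Inn(g)h_*$.
\end{lm}
\begin{proof}
Let $T\in W'_E$ be a generic torsion point. Let $\tau\in\Delta$ act as a sufficiently divisible positive power of the horizontal shear. We claim:
\begin{quote}
$(*)$ An element $\gamma\in\pi_1W'_E$ which commutes with $s_T(\tau)$, and whose coordinates in $H$ all vanish, is trivial.
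\end{quote}
At the first level where $\gamma$ is nontrivial, it lies in the group of a punctured torus. The shear acts there by positive twists about horizontal curves. The height of the base point differs from the heights of all the punctures. By Lemma \ref{lm:twist}, $\gamma$ is a power of the horizontal loop at this level. Such powers are detected in $H$, which proves $(*)$. The same holds for the vertical shear. An open subgroup of $\Delta$ has no invariants in $H$, so it also follows that $s_T$ has trivial centralizer in $\pi_1W'_E$.

Put $\alpha=h_*$ and $\beta=F_{W'}^{-1}\alpha F_W$, and take a generic torsion point as base point. A topological path $p$ in $W_E$ to another generic torsion point gives a section $s_p$. By the definition of a lift, $\beta s_p=\Inn(g_p)\alpha s_p$ on an open subgroup, for a unique $g_p$. Since $\alpha$ and $\beta$ agree in $H^{r'}\rtimes\Delta$, the coordinates of $g_p$ in $H$ vanish.

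Let $p'$ be $p$ followed by a path of constant height. A suitable $\tau$ fixes this path pointwise, so $s_p(\tau)=s_{p'}(\tau)$. Then $(*)$ gives $g_p=g_{p'}$. The same holds for paths of constant abscissa.

Every loop $\gamma$ in $W_E$ is homotopic to a staircase of such paths, with generic torsion corners. Hence $g_\gamma=g_1$, which means that $\beta(\gamma)=g_1\alpha(\gamma)g_1^{-1}$. So $\beta$ and $\Inn(g_1)\alpha$ agree on an open normal subgroup. Its image has trivial centralizer in $\pi_1W'_E$, so they agree everywhere.
\end{proof}

Let $X$ be a fibered complement \eqref{eq:fibered} over $\Q$. After a triangular change of coordinates, each $S_i$ contains $0$ and consists of integral forms. Choose positive integers $N_r,\dots,N_1$, in this order, so that $cN_i$ divides $N_j$ whenever a difference from $S_i$ is $c$ times a defining form of level $j$. The characters $N_i(x_i-a)$ then define a fibered elliptic complement $W$. We call it a \emph{model} of $X$.

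\begin{lm}
Every model has a lift.
\end{lm}
\begin{proof}
Let $W_i$ be the $i$th level. The forms $N_ia$, for $0\ne a\in S_i$, define a homomorphism $W_{i-1}\to X_m$. Let $X'$ be the pullback of $X_{m+1}$ under multiplication of the last coordinate by $N_i$. Then $W_i=W_{i-1}\times_{X_m}X'$. Since $X'\to X_m$ is a fibration, the same formula holds for fundamental groups.

By Lemma \ref{lm:rigid}, we can adjust the lift to $X'$ so that it agrees over $X_m$ with the lift to $W_{i-1}$. We get an automorphism of $\pi_1W_i$. For a generic torsion point, the two conjugating elements agree over $X_m$ by uniqueness. So this automorphism is a lift, after an inner adjustment.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}
Near the origin, $W_E$ is the cone over $X$. Let $\zeta\in\pi_1W_E$ be the scalar rotation. Let $\mathcal T(W)$ be the groupoid whose objects are the conjugates of $\zeta$, and whose arrows are conjugating elements modulo $\zeta$. By Lemma \ref{lm:local}, it is naturally equivalent to $\Pi(X)$.

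The lift $F_W$ preserves the conjugacy class of $\zeta$. For $W=\EE\setminus0$ this holds by construction. For $W=\EE\setminus\EE[N]$, the lift permutes the punctures and commutes with the inclusion into $\EE\setminus0$, so it fixes the puncture $0$. In general, an integral point of the cone gives a homomorphism $\EE\setminus\EE[N]\to W$ taking $\zeta$ to $\zeta$, and Lemma \ref{lm:rigid} applies.

Thus $F_W$ acts on $\mathcal T(W)$. These actions commute with homomorphisms, and the uniqueness in Lemma \ref{lm:rigid} makes them coherent. After enlarging the $N_i$, every linear map of complements is induced by a homomorphism of models. Any two choices of model or homomorphism are dominated by a third. We obtain an element of $\GG_\Q$.

Finally, $X_2$ is a model of $M_3$. Its local group is the pure braid group of three nearby points. This is the image of a conjugate of the standard three-strand subgroup in the braid group on six strands. So $F$ acts on it in the standard way, up to conjugation in $\pi_1X_2$. The monodromy of $\EE$ acts on the tangent cone by scalars, so we may take the conjugating element in the fiber group. Hence the outer automorphism induced on $\pi_1M_3$ is that of $F$.\qed

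\section{Equivariant curves}\label{sec:curves}
From now on $K$ is a PAC field with $K=K^{\solv}$, and $F\in\GG_K$.

\begin{defi}
A \emph{configuration} of degree $D$ is a finite set of distinct forms of degree $D$. A configuration of $n$ forms over $K$ is \emph{good} if it defines an equivariant morphism $Z\to M_n$, for some complement $Z\subset\PP^1$ over $K$. It is \emph{good at $x$} if $Z$ can be chosen to contain $x$.
\end{defi}
Configurations of degree one are linear, hence good.

\subsection{Pencils of lines}
Consider a family $f(t,y)=(\beta_i(t)-\alpha_i(t)y)_i$. Suppose that the ratios $(\beta_i-\beta_j)/(\alpha_i-\alpha_j)$, for $\alpha_i\ne\alpha_j$, are forms. Let $\mathcal C$ be the set of these \emph{collision forms}.
\begin{lm}\label{lm:pencil}
Let $s,s'\notin\mathcal C$ be forms of the same degree as the collision forms. If $\mathcal C\cup\{s\}$, $\mathcal C\cup\{s'\}$ and $f(t,s')$ are good, then so is $f(t,s)$.
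\end{lm}
\begin{proof}
If $m=|\mathcal C|\le1$, then $f$ is independent of $y$ as a map to $M_n$. Otherwise take $Z$ small, and consider the surface $Z\times_{M_m}M_{m+1}$ of pairs $(t,y)$ with $y\notin\mathcal C(t)$. Its groupoid is the corresponding fiber product, so $F$ acts on it. The fibers and the sections $s,s'$ are equivariant. The map $f$ is linear on each fiber and equivariant along $s'$. Every arrow is a composite of arrows in fibers and an arrow along $s'$. So $f$ is equivariant, and so is its restriction to $s$.
\end{proof}

\subsection{Lowering the degree}\label{sec:lower}
Let $(\beta_i)$ have degree $D\ge2$. Let $q_j$ be its differences, taken up to scalars, and choose a root $a_j$ of each. For a general point $b$, put
$$p_j=\frac{q_j}{t-a_j},\qquad Q_j=\frac{q_j}{q_j(b)},\qquad u_j=\frac{p_j}{p_j(b)},\qquad\alpha_j=\frac{t-a_j}{b-a_j}.$$
Let $R,R'$ be general forms of degrees $D$ and $D-1$, with value $1$ at $b$.

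The family $(\beta_i-\beta_i(b)y)$ has collision forms $Q_j$. The family $\{0\}\cup\{\alpha_j(u_j-y)\}$ equals $\{0\}\cup\{Q_j\}$ at $y=0$. Its collision forms are the $u_j$ and, for $a_j\ne a_l$, the forms
\begin{equation}\label{eq:C}
C_{jl}=\frac{(t-a_j)(b-a_l)u_j-(t-a_l)(b-a_j)u_l}{(a_j-a_l)(t-b)}.
\end{equation}
Apply Lemma \ref{lm:pencil} to the second family with $(s,s')=(0,R')$, then to the first with $(s,s')=(0,R)$. If all choices are rational over $K$, we find that $(\beta_i)$ is good as soon as its five \emph{descendants}
\begin{gather*}
\{\beta_i-\beta_i(b)R\},\qquad\{Q_j\}\cup\{R\},\qquad\{0\}\cup\{\alpha_j(u_j-R')\},\\
\{u_j,C_{jl}\}\cup\{0\},\qquad\{u_j,C_{jl}\}\cup\{R'\}
\end{gather*}
are good. In the first three, all differences are divisible by $t-b$, and we remove this factor. So all five have degree $D-1$. Forms of degree at most four split over $K$, and we conclude:

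\begin{lm}\label{lm:five}
A configuration over $K$ of degree at most five with split differences is good.
\end{lm}

We shall need the differences of the descendants. Those involving $R$ or $R'$ are generic forms, possibly times one linear factor. The others have the shape $G/(t-b)$, with
\begin{equation}\label{eq:G}
G=\sum_PL_P(t,b)\frac{P(t)}{P(b)}.
\end{equation}
Here $P$ runs over at most four non-proportional forms $p_j$, and $L_P$ has degree at most one in each variable.

\subsection{Images under a generic polynomial}
Let $s_1,\dots,s_n$ be forms over $K$ of degree $d\ge10$, whose differences are split and pairwise coprime. For forms $c_1,\dots,c_N$ of degree $d$, with $N\ge100$, put
\begin{equation}\label{eq:psi}
\psi(z)=(N+1)\int_0^z\prod_j(w-c_j)\,dw.
\end{equation}
Let $\Psi(c)$ be the configuration of all $\psi(s_i)$ and $\psi(c_j)$. Fix $x\in\PP^1(K)$, and prescribe values $c_j(x)\in K$ for which the points of $\Psi(c)$ are distinct at $x$.

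\begin{prop}\label{prop:generic}
The $K$-rational $c$ for which $\Psi(c)$ is good at $x$ are Zariski dense among those with the prescribed values.
\end{prop}
\begin{proof}
We take $c$ generic and lower the degree repeatedly, with new independent variables $b,R,R'$ at each stage. All configurations of a given stage are treated together. We show that one reaches degree five, with split differences, over a \emph{regular} extension of $K$. Since $K$ is PAC, all the data can then be specialized to $K$, in any given dense open set. Lemma \ref{lm:five} and Section \ref{sec:lower} show that the specialization is good.

\smallskip\emph{Step 1: the induction hypothesis.} A difference of $\Psi(c)$ has the form
$$\psi(p)-\psi(p')=(p-p')^\nu X,\qquad1\le\nu\le3.$$
By Lemmas \ref{lm:sections} and \ref{lm:hermite}, $X$ is full, and these \emph{original} differences are pairwise coprime. Adjoin the roots of all $p-p'$. This is a regular extension by Lemma \ref{lm:regular}. Each $X$ stays full, because $\deg X>d$.

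To deal with $x$, write $\Psi(c)=(\beta_i)$, translated so that all $\beta_i(x)\neq0$. Enlarge it by the forms $\beta_i(x)\mu$, with $\mu$ generic subject to $\mu(x)=1$. The space $X'$ of Lemma \ref{lm:basepoint} is a fiber of a forgetful map, hence $\pi_1$-injective in the space of enlarged configurations. So if the enlarged configuration is good, then $\Psi(c)$ is good at $x$.

Call a form \emph{pure} if it is full, or is a linear form times a full form. The added differences are pure. Our induction hypothesis is that the current field $E$ is regular over $K$, and that each difference is either pure or \emph{impure} in the following sense. An impure difference is a divisor $XY$ of an original difference, with the same $X$, still full, and with $Y$ split of degree at least two. We show that this hypothesis passes from degree $D\ge7$ to degree $D-1$.

\smallskip\emph{Step 2: choice of roots.} If $q_j$ has a linear factor, let $a_j$ be a root of one. If $q_j$ is full, we must adjoin a root.

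Consider the Galois group over $E\Qbar$ of all the full forms in sight. Its largest perfect subgroup is a product of simple alternating groups, each acting diagonally on the roots of several forms of the same degree. Since $D\ne6$, the root sets belonging to one factor $A_D$ are canonically identified. Adjoin corresponding roots. The new field is regular by Lemma \ref{lm:regular}. Over it, $p_j$ is full for every pure $q_j$, and the factors $X$ of impure differences remain full. In particular, any two $p_j$ are proportional or coprime. We continue to call the field $E$.

It remains to examine the forms \eqref{eq:G}. If only one $P$ occurs, then $G/(t-b)$ is proportional to $P$, and there is nothing to prove.

\smallskip\emph{Step 3: some full $P$ has $L_P\ne0$.} Let $r$ be a root of $P$. At the place $b=r$ of $E\Qbar(b)$, the form $P(b)G/(t-b)$ reduces to
\begin{equation}\label{eq:reduce}
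L_P(t,r)\,\frac{P(t)}{t-r}.
\end{equation}
The second factor is full of degree $D-2$ over the residue field. By Hensel's lemma, the Galois group of $G/(t-b)$ contains the alternating group on $D-2$ of its $D-1$ roots. So it either fixes the last root or contains $A_{D-1}$. Thus $G/(t-b)$ is pure.

This covers every $G$ in whose construction a pure $q_l$ takes part. Indeed, $C_{jl}=u_l$ if $u_j=u_l$. Otherwise the coefficient of $u_l$ in \eqref{eq:C} determines both $a_l$ and $a_j$. So it can cancel only in $C_{jl}-C_{j'l}$ with $a_j=a_{j'}$. Impure differences are coprime, so one of $q_j,q_{j'}$ is then pure, and its coefficient survives.

\smallskip\emph{Step 4: all the $q_j$ taking part are impure.} At most eight of the forms $s_i,c_i$ occur as their endpoints $p,p'$. Call these \emph{special}, and call the other $c_i$ \emph{free}. Let $E_0$ be the algebraic closure of the field generated over $K$ by $b$ and the special forms. Write the original differences as $\tilde q_j=Z_jp_j$, where $Z_j$ is the product of the linear factors removed so far, and write $p_j=X_jY_j$. Then
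$$G=\sum_j\kappa_j(t)\tilde q_j(t),\qquad\kappa_j(t)=\frac{L_j(t,b)Z_j(b)}{Z_j(t)\tilde q_j(b)}.$$
Fix the values at $b$ of the free forms. This fixes the $\kappa_j$. By Lemmas \ref{lm:sections} and \ref{lm:hermite}, we have $G=X'Y'$, where $X'$ is full and the roots of $Y'$ do not move.

We claim that the roots of $Y'$ lie in $E_0$. At a root $t_0\notin E_0$ the special points are distinct, and the combination of integrals defining $G(t_0)$ is zero as a functional. So $(\kappa_j(t_0))$ is a cycle on the graph whose edges are the pairs of endpoints. Since $(\tilde q_j(b))$ is a coboundary on this graph, we get $\sum_jL_j(t_0,b)Z_j(b)/Z_j(t_0)=0$. This must be an identity in $t_0$. The $Z_j$ are nonconstant and coprime, so each $L_j$ is proportional to $Z_j$. Then the $\kappa_j$ are constant and $G=0$, a contradiction.

Thus $Y'$ is independent of the free forms. Multiply $G$ by $\tilde q_j(b)$, and specialize the free forms to a general solution of $X_j(b)=0$. This shows that $Y'$ divides $(t-b)L_jY_j$ for every $j$.

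By \eqref{eq:C}, each $L_j$ is a multiple of $t-a_j$ or of $t-b$. The only exception is $u_j-C_{jl}$, where both coefficients are multiples of $t-a_l$. The forms $(t-a_j)Y_j$ are pairwise coprime. Hence $Y'/(t-b)$ has degree at most one.

We must still check that $X'$ remains full over $E(b)$. Its geometric monodromy group in the variable $b$ is normal in its Galois group, so it suffices to show that this group is nontrivial. Suppose it is trivial, and take a second variable $b'$. Then the roots of $X'(t,b)$ and of $X'(t,b')$ are in Galois-invariant bijection. Prescribe the values of the free forms at $b'$ as well. The proof of Lemma \ref{lm:sections} shows that the Galois group is transitive on pairs of distinct roots, one from each form. So the bijection is equality, and $X'$ is independent of $b$. It then divides each $L_jp_j$, which is impossible. Therefore $G/(t-b)$ is pure.

\smallskip\emph{Step 5: the end.} Impure differences disappear within $3d$ stages, so all differences are pure at $D=6$. Adjoin all their roots, and take $a_j$ from the linear factor when there is one. The $p_j$ are squarefree, and are pairwise proportional or coprime. For each $G$, choose $P$ with $L_P\ne0$, and a root $r$ of $P$ with $L_P(t,r)\not\equiv0$. The form \eqref{eq:reduce} is split, with at most one double root. By Lemma \ref{lm:regular}, each difference of degree five has a regular splitting field, and their compositum is regular.
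\end{proof}

\section{Towers of polynomials}
Proposition \ref{prop:generic} concerns points which move rationally and collide one pair at a time. We now encode a finite cover in such a motion.

\subsection{Simple families}
Let $\BB$ be the total space of a sum of line bundles of degrees at least $10$ on $\PP^1$, with a $K$-point $h$ over $x$. A \emph{family of points} over $\BB$ consists of two pieces of data in a line bundle $\OO(d)$, with $d\ge10$. The first is a finite set $R$ of sections. The second is the set $S$ of roots of a monic polynomial of degree $n$, whose $i$th coefficient is a section of $\OO(id)$. Everything is defined over $K$. The number of \emph{coincidences} at a point of $\BB$ is $n+|R|$ minus the number of distinct values there.

\begin{defi}
The family is \emph{simple} if:
\begin{enumerate}
\item there is no coincidence at $h$, and $S$ is split at $h$;
\item two or more coincidences occur only in codimension at least two;
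\item each geometric component of the hypersurface of coincidences is defined over $K$.
\end{enumerate}
\end{defi}

Enlarge $\BB$ by coordinates $c_1,\dots,c_N\in\OO(d)$, define $\psi$ by \eqref{eq:psi}, and put $M(z)=\prod_{s\in S}(z-\psi(s))$. Let $S'$ be the set of the $n-1$ critical values of $M$, and let $R'=\{0\}\cup M\psi(R\cup\{c_j\})$. All finite critical values of $M\circ\psi$, and the image of $S\cup R$, lie in $S'\cup R'$.

\begin{lm}\label{lm:tower}
If $(S,R)$ is simple and $n\ge2$, then $(S',R')$ is simple for large $N$ and suitable values of the $c_j$ at the base point. These choices depend only on the fiber of $(S,R)$ at $h$.
\end{lm}
\begin{proof}
Two coincidences involve $S$ and at most four points $r$ of $R\cup\{c_j\}$. Fix these \emph{source points} and vary the other $c_j$. Consider the values $y_s=\psi(s)$ and $y_r=\psi(r)$, modulo translation. By Lemma \ref{lm:hermite}, they give a flat surjection onto the space of all tuples $y$ having the coincidences of the source points.

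The map from $y$ to the unordered critical values of $M$ and the values $M(y_r)$ is weighted homogeneous, with a single point over zero. So it is finite, between spaces of equal dimension. Thus two coincidences impose codimension two on $y$. They impose codimension at least one if $y$ already has a coincidence. One source coincidence has codimension one, and two have codimension at least two. This proves (2).

For (3), we may pass to the splitting cover of $S$, which is geometrically irreducible by (1). The components given by source coincidences are defined over $K$. In the space of tuples $y$, the other coincidences are parametrized by $M=\lambda+PM_0$, where $\lambda$ and the monic polynomial $M_0$ are arbitrary and $P$ is one of
$$(z-w)^3,\quad(z-w)^2(z-w')^2,\quad(z-w)^2(z-y_r),\quad(z-y_r)^2,\quad(z-y_r)(z-y_{r'}).$$
In each case the splitting field of $M$ is regular, as one sees at $\lambda=\infty$. So these components are defined over $K$. By Lemma \ref{lm:hermite}, the fibers of the map from the $c_j$ to $y$ have at most two components. Since $K$ has no quadratic extension, (3) follows.

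For the same reason, and by Lemma \ref{lm:regular}, the splitting field of $M'$ at $h$ over $K(c)$ is regular. Since $K$ is PAC, we can choose the values of the $c_j$ so that (1) holds.
\end{proof}

\subsection{The family attached to a cover}
Call a connected cover of a curve over $K$ \emph{regular} if its Galois closure is geometrically connected. Let $\pi:C\to\PP^1$ be a regular branched cover of degree $em$, with $e\ge2$. Suppose that its branch points are the zeros of a split squarefree form $\delta$, and that every point above them has ramification index $e$. Let $y\in C(K)$ lie over $x$, with $\delta(x)\ne0$.

To monic polynomials $A$ and $B$ in $z$, with $\deg A=m$, and a value $v$, we attach
$$\varphi=A^eB,\qquad R=\{0,v\},\qquad S=\{\varphi(w):(eA'B+AB')(w)=0\}.$$

\begin{lm}\label{lm:first}
For $\deg B$ large there are two simple families of this shape, with the same $(A,B,v)$ at the base point:
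\begin{enumerate}
\item a family over a base $\BB$, for which $C$ embeds generically among the roots of $\varphi-v$;
\item the family over the base $\BB^+$ whose coordinates are the coefficients of $A$ and $B$ and a point $z_0$, with $v=\varphi(z_0)$. At the base point, $z_0$ is the root given by $y$.
\end{enumerate}
\end{lm}
\begin{proof}
\emph{Choice of $z$.} Take a general section $z$ of $\pi^*\OO(d)$, with $d$ large. It separates the fiber over $x$ and the fibers over the branch points, and it gives a local parameter at each ramification point. In any other fiber it identifies at most one pair of points. The components of $C\times_{\PP^1}C$ are defined over $K$, since $C$ is regular. So Lemma \ref{lm:sections}, applied to $\pi_*\OO_C(d)$, lets us place all these double points over $K$-points. Let $M_C$ be the characteristic polynomial of $z$. At a branch point $r$ we have $M_C=A_r^e$, with $A_r$ squarefree.

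\smallskip\emph{Choice of $A$.} Choose $A_*$ equal to $A_r$ at each branch point. At $x$, require that its roots and critical points be simple and rational. Require also that it take distinct nonzero values on its critical points and on the roots of $M_C$. This is possible by Lemma \ref{lm:regular}.

Put $A=A_*+\delta a$, where $a$ is a form vanishing at $x$. The conditions that $A$ have a double root, or share a root with $M_C$, define curves in the $(t,a)$-surface. Their components are defined over $K$, and their sheets are distinct over $x$. By Lemma \ref{lm:sections}, we can choose $a$ so that these events occur one at a time, over $K$-points, and away from the double points of $z$.

\smallskip\emph{Choice of $v$ and $B$.} On $C$, the section $A(z)^e/\delta$ is a unit above the branch points. Let $v$ be the product of $\delta$, the norm of this section, and a split form with new zeros, of the degree required by homogeneity. Then $v/A(z)^e$ is regular on the curve $M_C=0$, because $A$ is a unit at the singular points of that curve. So it is the restriction of a polynomial $B_0$. Put
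$$B=B_0+M_CB_1,$$
and let the coefficients of the monic polynomial $B_1$ be the coordinates of $\BB$. Then $\varphi(z)=v$ on $C$.

\smallskip\emph{Simplicity.} Coincidences come from $v=0$, multiple roots of $AB$ or of $\varphi-v$, degenerate critical points, and equal critical values. By our choices, at each $t$ at most one of these is forced for all $B_1$. It is a zero of $v$, a double root of $A$, or a double point of $z$, and it lies over a $K$-point. Note here that $B$ is nonzero at every common root of $A$ and $M_C$.

Each further coincidence imposes one linear condition on the jets of $B_1$, in excess of the number of points free to move. For large degree, the conditions for any two coincidences are independent by Hermite interpolation. This gives (2). It also shows that the horizontal components are images of affine bundles over $C$, over the components of $A=0$, or over spaces of one or two free points. All of these are defined over $K$, which gives (3).

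At $x$, interpolation shows that $eA'B+AB'$ is full, as in Lemma \ref{lm:hermite}. So we can choose the base point to satisfy (1).

The same count applies to $\BB^+$, with $B$ in place of $B_1$. There the forced coincidences are the multiple roots of $(z-z_0)A$.
\end{proof}

\section{Applications}

\subsection{Regular covers}
\begin{thm}\label{thm:regular}
Let $Z\subset\PP^1$ be a complement over $K$, let $Y\to Z$ be a regular finite \'etale cover, and let $y\in Y(K)$ lie over $x$. Then $F$ preserves the subgroup $\pi_1(Y,y)$ of $\pi_1(Z,x)$. Moreover, if $Z$ is hyperbolic, then $F$ fixes every $K$-rational cusp of $Y$.
\end{thm}
\begin{proof}
We may shrink $Z$ around $x$. Let $e\ge2$ be a multiple of all the ramification indices. Let $\delta$ be a split squarefree form of degree divisible by $e$, vanishing at the punctures and at some new points. Then $Y(\delta^{1/e})$ is regular, all its ramification indices over the zeros of $\delta$ equal $e$, and it has a $K$-point over $y$. The groups of two such covers, with disjoint sets of new points, generate that of $Y$. So we may assume that $Y$ is open in a curve $C$ as in Lemma \ref{lm:first}.

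Apply Lemma \ref{lm:tower} repeatedly to both families of Lemma \ref{lm:first}, with the same choices, until $S$ is a single section. Then append one more polynomial $\psi$. By Lemma \ref{lm:sections} and Proposition \ref{prop:generic}, each enlarged base has a dense set of sections through the base point along which the final configuration is good at $x$.

Trivialize the line bundles on an affine chart containing $x$. Let $\Lambda$ be the space of all parameters $(A,B,v,c,\dots)$ of the tower with no coincidence at any stage. Let $\Lambda^+\to\Lambda$ be the cover given by the roots of $\varphi-v$, and let $\Phi:\Lambda\to\Conf_l$ be the final configuration. The two sections give pointed curves
$$\alpha:Z\to\Lambda,\qquad\alpha^+:Z^+\to\Lambda^+,$$
with the same base point in $\Lambda$. By Lemma \ref{lm:sections}, we can take $\alpha^+$ surjective on $\pi_1$. Both $\Phi\alpha$ and $\Phi\alpha^+$ commute with $F$ on $\pi_1$. Indeed, $\Conf_l\simeq M_l\times\mathbb{G}_m$, and the second factor is handled by Lemma \ref{lm:inertia}.

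Next, $\ker\Phi_*\subset\pi_1\Lambda^+$. To see this, let $\Theta$ be the composite of all polynomials of the tower. It is monic, its finite critical values lie in the final configuration, and it maps the roots of $\varphi-v$ into that configuration. Monic polynomials with a marked preimage point, up to translation of the variable, form a finite Hurwitz cover of $\Conf_l$. The cover $\Lambda^+$ embeds in its pullback to $\Lambda$, which proves the inclusion.

It follows that
$$\pi_1(Y,y)=\alpha_*^{-1}(\pi_1\Lambda^+)=(\Phi\alpha)_*^{-1}\big((\Phi\alpha^+)_*\pi_1Z^+\big),$$
and the right side is preserved by $F$.

By Lemma \ref{lm:inertia}, $F$ now permutes the cusps of $Y$ over each puncture $r$. Let $y_0$ be a rational one. By Lemma \ref{lm:sections}, there is a function $w$ on $Y$ with a simple zero at $y_0$, which is a unit at the other cusps over $r$, and whose divisor lies over $K$-points different from $x$. The cover $Y(\sqrt w)$ is regular, so $F$ preserves it. Hence $F$ fixes $y_0$, the only cusp over $r$ where it ramifies.
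\end{proof}

\begin{cor}\label{cor:cusps}
Let $Y\to Z$ be a regular Galois cover of a hyperbolic complement, split over $x$, and let $r$ be a puncture. Then $F$ acts on the cusps of $Y$ over $r$ as some $\sigma\in\Gamma_K$.
\end{cor}
\begin{proof}
Let $G$ be the group of the cover. Remove from $Z$ another point with split fiber. Then $F$ fixes all the new cusps, and $G$ permutes them simply transitively. So $F$ acts trivially on $G$, and its action on cusps commutes with $G$.

Take a cusp $y_0$ over $r$, and let $G_0\subset G$ be the stabilizer of its $\Gamma_K$-orbit. Its image in $Y/G_0$ is rational, hence fixed by $F$. So $Fy_0\in G_0y_0=\Gamma_Ky_0$. Since $G$ is transitive on the cusps over $r$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pac}}
By Proposition \ref{prop:radical}, we may take $k=K$ as above. Let $Z_0=\A^1\setminus S_0$ be a hyperbolic complement with a base point $o$, and fix $d$. We show that $F$ acts on the connected covers of $Z_0$ of degree at most $d$ as an element of $\Gamma_K$. These covers need not be defined over $K$, so we realize them as cusps of a regular cover.

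For a configuration $y=(y_{s,j})$, with $s\in S_0$ and $1\le j\le d$, consider the connected covers of $\A^1$ of degree at most $d$ which are branched only over $y$, and at most simply. Let $\mathcal H_y$ be the set of their isomorphism classes. These sets are the fibers of a finite \'etale cover of configuration space, defined over $K$.

The Galois closure of this cover is regular. Indeed, degenerate the sphere to a chain of three-pointed spheres, each containing a point of $y$. Every component of an admissible cover of this chain has the form $z^a$ or $z^a(1-z)^{a'}$, with rational nodes. So all the admissible covers are defined over $K$. Their smoothings are obtained by extracting roots of the gluing parameters \cite{hmu}. Lemma \ref{lm:regular} now applies.

Since $K$ is PAC, we can choose $y$ over $K$, disjoint from $S_0\cup\{o\}$, so that $\Gamma_K$ acts trivially on $\mathcal H_y$. Each member of $\mathcal H_y$ has symmetric monodromy. It descends to $K$, since it has no automorphisms in degree at least three, and descent is clear in lower degree. It is regular and has a $K$-point. By Theorem \ref{thm:regular}, $F$ also acts trivially on $\mathcal H_y$.

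Move the points along the line $y_{s,j}(t)=s+t(y_{s,j}-s)$. Let $Z$ be the set of $t$ for which they are distinct from each other and from $S_0\cup\{o\}$. The group $\pi_1(Z,1)$ acts on $N=\pi_1(Z_0\setminus y,o)$. Both $F$ and $\Gamma_K$ respect this action, because the total space is a complement and the section $o$ is linear.

An inertia group $I$ at $t=0$ acts by twists around the clusters at the points of $S_0$. By Lemma \ref{lm:twist}, its fixed subgroup $N^I$ maps isomorphically onto $\pi_1(Z_0,o)$. Restricting $\eta\in\mathcal H_y$ to $N^I$ therefore gives a cover $D(I,\eta)$ of $Z_0$. This construction commutes with $F$ and with $\Gamma_K$. It is invariant under the simultaneous action of $\pi_1Z$ on $I$ and $\eta$. Every connected cover of degree at most $d$ occurs, because a permutation of $d$ letters is a product of fewer than $d$ transpositions.

The kernel of the action of $\pi_1Z$ on $\mathcal H_y$ defines a Galois cover of $Z$ which is split over $1$, hence regular. By Corollary \ref{cor:cusps}, there is $\sigma\in\Gamma_K$ such that $F(I)$ and $\sigma(I)$ are conjugate under this kernel, for every $I$. Hence
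$$F\,D(I,\eta)=D(F(I),\eta)=D(\sigma(I),\eta)=\sigma\,D(I,\eta).$$

By compactness, one $\sigma$ works for all $d$ and all $Z_0$. Replace $F$ by $\sigma^{-1}F$. Then $F$ preserves every open normal subgroup of each $\pi_1(Z_0,o)$. Such an automorphism of a nonabelian free profinite group is inner \cite{jarden}. So $F=\Inn(g_o)$, compatibly with shrinking $Z_0$.

By \eqref{eq:w}, $F$ sends each path $w$ from $o$ to another point to $wg_o^{-1}$. Composing two such paths gives $g_o=1$. So $F$ is trivial on all lines. Any two $K$-points of a complement are joined by two general lines, each surjective on $\pi_1$. Hence $F=1$.\qed

\subsection{The Grothendieck--Teichm\"uller group}
\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:operad}]
Let $F\in\GT$. By Theorems \ref{thm:lift} and \ref{thm:pac}, it induces the same outer automorphism of $\pi_1M_3$ as some $\sigma\in\Gamma_\Q$. The map $\GT\to\mathrm{Out}(\pi_1M_3)$ is injective, so $F=\sigma$. The corollary follows from \cite{horel,bhr}.
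\end{proof}

\appendix
\section{Twists and fixed points}\label{app:fix}

\begin{lm}\label{lm:twist}
Let a punctured surface be cut into pieces by disjoint simple closed curves. Let $\tau$ be a product of positive powers of the Dehn twists about these curves, and take the base point in a piece $\Sigma_0$. Assume that $\Sigma_0$ contains a puncture, or that $\Sigma_0$ is an annulus and all other pieces contain punctures. Then the subgroup of $\pi_1$ fixed by $\tau$ is the image of $\pi_1\Sigma_0$.
\end{lm}
\begin{proof}
Let $\gamma$ be fixed, and pass to a finite cover. A power of $\tau$ lifts to a product of twists, with exponents $n_e>0$, about the lifted curves $c_e$. The lift of $\gamma$ runs from a piece $v$ to a piece $w$. Its intersection numbers $\gamma_e\in\widehat\Z$ with the $c_e$ form a unit flow from $v$ to $w$ on the dual graph. It suffices to show that $v=w$.

Invariance gives $\sum n_e\gamma_e[c_e]=0$ in the homology of the punctured cover. The relations among the $[c_e]$ are generated by boundaries of unpunctured pieces. So $(n_e\gamma_e)$ is the gradient of a function on pieces which vanishes on the punctured ones.

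In the first case this function is harmonic on the unpunctured pieces. The corresponding Dirichlet matrix is nonsingular over $\Q$, so the function vanishes, and $v=w$. In the second case, let $e,e'$ bound $v$. If $v\ne w$, then $\gamma_e=\pm n_{e'}/(n_e+n_{e'})$, which does not lie in $\widehat\Z$.
\end{proof}

\begin{lm}\label{lm:local}
Let $X$ be an open subset of $\C^r$ or $E^r$, fibered by the coordinates, whose punctures are locally affine functions of the earlier coordinates. Suppose that near a point $p$ it is the cone $\tilde X$ over a fibered complement in these coordinates. Let $\zeta$ be the scalar rotation about $p$. Then $\pi_1\tilde X$ maps isomorphically onto the centralizer of $\zeta$ in $\pi_1X$.
\end{lm}
\begin{proof}
Use induction on $r$. The element $\zeta$ acts on the last fiber by twists around the clusters of punctures, with base point in the disk around $p_r$. The group of this disk injects, and by Lemma \ref{lm:twist} it is the fixed subgroup. Compare the homotopy sequences of $\tilde X$ and $X$.
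\end{proof}

\begin{lm}\label{lm:smith}
Let a finite abelian group $A$ act on a filtered inverse system $X$ of smooth connected varieties. Suppose that, for every subgroup $B$ (including the trivial one), each component of $X^B$ is cofinally fibered and $\pi_1$-injective. Then the groupoid of splittings of $\pi_1[X/A]\to A$ is the disjoint union of the fundamental groupoids of the components of $X^A$.
\end{lm}
\begin{proof}
A splitting is an action of $A$ on the universal pro-cover $\widehat X$, which is $\mathbb{F}_p$-acyclic for all $p$ by goodness. Let $B$ have prime order $p$. At each finite level, the $B$-equivariant cohomology agrees with that of the fixed locus in degrees above the real dimension. Passing to the limit shows that $\widehat X^B$ is $\mathbb{F}_p$-acyclic. In particular, it is a single component of the preimage of $X^B$. By injectivity, it is the universal pro-cover of a component of $X^B$.

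Repeat with $A/B$. We find that $\widehat X^A$ is the universal pro-cover of one component of $X^A$. An element of $\pi_1X$ centralizes the splitting exactly when it preserves $\widehat X^A$.
\end{proof}

\section{Regular extensions and generic sections}
Here $K=K^{\solv}$. We use the fact that a $6$-transitive finite permutation group contains the alternating group. This is a consequence of the classification of finite simple groups \cite{cameron}.

\begin{lm}\label{lm:regular}
Let $E/K$ be regular.
\begin{enumerate}
\item Solvable extensions of $E$ are regular, and so are splitting fields of full forms.
\item An extension of $K$ is regular if it has a $K$-valuation with regular residue field.
\item A compositum of finitely many Galois extensions of $E$, each regular over $K$, is regular over $K$.
\item The splitting field of the derivative of $\prod(z-y_i)$ over $K(y_1,\dots,y_n)$ is regular.
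\end{enumerate}
\end{lm}
\begin{proof}
In (1) the field of constants is solvable over $K$. In (2) it embeds in the residue field.

For (3), take two extensions, with groups $G_1,G_2$. Let $G\subset G_1\times G_2$ be the group of the compositum and $N$ its geometric subgroup. Since $N$ surjects onto $G_2$, the group $G/N$ is a quotient of $G\cap G_1$. Since $N$ is normal and surjects onto $G_1$, it contains $[G\cap G_1,G_1]$. So $G/N$ is abelian, hence trivial.

For (4), specialize to $y_i=\epsilon^i$. The Newton polygon of the derivative has distinct slopes, so the derivative has distinct roots in $K((\epsilon))$.
\end{proof}

\begin{lm}\label{lm:sections}
Let $\BB$ be the total space of a sum of line bundles of degrees at least $10$ on $\PP^1$. Consider its sections with prescribed values at no more than three points.
\begin{enumerate}
\item Away from those points, the generic section meets a geometrically irreducible horizontal hypersurface in the roots of a full form.
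\item Suppose that one value $h$ is prescribed, and that $\mathcal D$ is a hypersurface not containing $h$. A general section avoids any given subset of $\mathcal D$ of codimension two in $\BB$, and is surjective on $\pi_1(\BB\setminus\mathcal D)$.
\item If moreover $K$ is PAC and the components of $\mathcal D$ are defined over $K$, then the $K$-rational sections which meet $\mathcal D$ only over $K$-points are Zariski dense.
\end{enumerate}
\end{lm}
\begin{proof}
For $j\le6$, consider sections with $j$ marked intersection points in distinct fibers. By interpolation they form an affine bundle over an open subset of the $j$th power of the hypersurface. This is irreducible, so the monodromy is $j$-transitive. Generic transversality gives simple roots. This proves (1), and (3) follows by Lemma \ref{lm:regular}.

The first claim of (2) is a dimension count. The universal section maps to $\BB\setminus\mathcal D$ with affine spaces as general fibers, so it is surjective on $\pi_1$. Over an open set of sections it is a topological fibration, with a section contracted to $h$. So its fiber is already surjective on $\pi_1$.
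\end{proof}

\begin{lm}\label{lm:hermite}
Let $g\ne0$ be a polynomial, and let $p_0,\dots,p_m$ be distinct points. Put $I_i(f)=\int_{p_0}^{p_i}fg$. Then $(I_1,\dots,I_m)$ is surjective on polynomials of degree less than $m+\deg g$. For $N\ge m+\deg g+12$:
\begin{enumerate}
\item any nonzero combination of the $I_i$, evaluated at $\prod_{j\le N}(z-c_j)$, is an absolutely irreducible polynomial in the $c_j$;
\item the generic monic polynomial of degree $N$ with prescribed values of the $I_i$ is full.
\end{enumerate}
\end{lm}
\begin{proof}
Surjectivity is Hermite interpolation for the primitive of $fg$.

The polynomial in (1) is symmetric and has degree at most one in each variable. Its irreducible factors involve disjoint sets of variables, which the symmetric group permutes. So it is irreducible, or constant, or a multiple of $\prod(w-c_j)$. In the last two cases the functional kills all polynomials of degree less than $N$, or all multiples of $z-w$. This contradicts surjectivity for $g$ or for $(z-w)g$.

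For (2), apply surjectivity to $g\prod_{i\le j}(z-w_i)$ with $j\le6$, and to $g(z-w)^2$. This gives $6$-transitivity and simple roots, as in Lemma \ref{lm:sections}.
\end{proof}

\end{document}
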